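\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Rmq}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}{\overline{\rho}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title[Degenerate stratifications in viscous fluids]{Asymptotic stability of degenerate and discontinuous stratifications in viscous fluids}
\author{Claude}
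\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the asymptotic stability of non-increasing density profiles for the three-dimensional inhomogeneous Navier--Stokes equations with gravity, in a periodic slab with no-slip walls. The profile may contain jumps, homogeneous layers and critical points of finite order, all at the same time. Earlier decay results required a uniformly negative density gradient or two homogeneous fluids.

We obtain three results. For every profile of finite type, the surfaces of constant density remain graphs and the density converges to its decreasing rearrangement at an algebraic rate. In particular, a piecewise analytic profile is asymptotically stable if and only if it is non-increasing. For an arbitrary non-increasing profile, the energy decay of a perturbation of size $\eps$ is established up to time $\eps^{-p}$, for any $p$. Lastly, both statements hold for the viscous Boussinesq and Stokes-transport systems.

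The main point is the time integrability of the velocity, obtained from a decomposition of the slab adapted to the support of the density gradient. The loss of tangential derivatives is compensated by an estimate for the exact linearization, written in the good unknown.
\end{abstract}

\maketitle

\section{Introduction}

A viscous incompressible fluid of variable density, subject to gravity, obeys the system
\begin{equation}\label{INS}
\begin{cases}
\pa_t\rho+u\cdot\nabla\rho=0,\\
\rho(\pa_tu+u\cdot\nabla u)-\Delta u+\nabla p=-\rho e_3,\\
\dv u=0,\qquad u|_{\pa\Omega}=0.
\end{cases}\tag{INS}
\end{equation}
We work in $\Omega=\T^2\times(0,1)$, with $\T=\R/\mathbb Z$, horizontal variable $x$ and height $y$. Viscosity and gravity are set to $1$ by rescaling time and density. Each \emph{profile} $\br:(0,1)\to[\rho_-,\rho_+]$, where $0<\rho_-\le\rho_+<\infty$, defines a state of rest $(\br(y),0)$.

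According to the criterion of Rayleigh \cite{Ray}, extended to viscous fluids by Chandrasekhar \cite{Cha}, this state is linearly stable exactly when $\br$ is non-increasing. Nonlinear instability for smooth profiles that increase somewhere is due to Jiang and Jiang \cite{JJ}. On the stable side, convergence at a rate is known in two situations.

The first is a smooth profile with $\sup\br'<0$. We refer to Dalibard, Guillod and Leblond \cite{DGL} and Park \cite{Park1} for the Stokes-transport system, to Park \cite{Park2} for the Boussinesq system, and to Dong, Li and Sun \cite{DLS} for \eqref{INS} in an infinite slab. For the porous media equation see \cite{Elg,BCP,BCSW}. The second situation is a single jump between two homogeneous fluids. It is treated by Wang, Tice and Kim \cite{WTK}, with a free upper surface, and by Gancedo, Granero-Belinch\'on and Salguero \cite{GGS} for Stokes flow.

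Under the sole condition $\br'\le0$, even nonlinear Lyapunov stability is very recent. Jiang and Zheng \cite{JZ} prove it for $C^2$ profiles, with the density measured in $L^2$. For localized perturbations in an infinite slab they also get convergence, without a rate. In a bounded container they obtain weak convergence along subsequences to an unidentified hydrostatic state. To our knowledge it has remained open whether a degenerate profile attracts its perturbations in a domain of finite volume, even for a homogeneous layer lying on a linearly stratified one.

Our purpose is to answer this question for all profiles that do not degenerate to infinite order (Theorem \ref{thm:main}), and to give a long-time result for the remaining ones (Theorem \ref{thm:all}).

\subsection{The isopycnal formulation}
As in \cite{BD,BCSW}, we use the surfaces of constant density as coordinates. Since $\br$ may be locally constant, we prescribe a transported foliation by graphs:
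\[
\Theta(t,x,z)=(x,z+h(t,x,z)),\qquad \rho\circ\Theta=\br(z).
\]
A prime on a vector denotes its horizontal part. We set $J=1+\pa_zh$ and
\[
P=J^{-1}\nabla\Theta,\qquad G=J\,\nabla\Theta^{-1}\nabla\Theta^{-T},\qquad v=u\circ\Theta,\qquad q=p\circ\Theta,
\]
\[
V=P^{-1}v=(Jv',\,v_3-v'\cdot\nabla_xh),\qquad D=\pa_t+v'\cdot\nabla_x,\qquad a=Dv.
\]
Let $\cV=\{\Phi\in H^1_0(\Omega)^3:\dv\Phi=0\}$. By the Piola identity $V\in\cV$, and the transport of the graphs reads
\begin{equation}\label{kin}
\pa_th=V_3,\qquad\text{whence}\qquad \pa_tJ=-\dv_xV'=-\dv_x(Jv').
\end{equation}
The operator $D$ is the material derivative, and the momentum equation becomes
\begin{equation}\label{strong}
\br J(a+e_3)-\dv(G\nabla v)+P^{-T}\nabla q=0 .
\end{equation}
We introduce the measure $\mu=-\br'$ on $(0,1)$, its support $S\subset[0,1]$, and
\[
\langle f,g\rangle_\mu=\iint fg\,dx\,d\mu(z),\qquad \|f\|_\mu^2=\langle f,f\rangle_\mu .
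\]
For $\Phi\in\cV$ one has $Je_3\cdot P\Phi=\dv((z+h)\Phi)$ and $\int\Phi_3\,dx=0$. Testing \eqref{strong} with $P\Phi$ therefore gives
\begin{equation}\label{weak}
\int\br J\,a\cdot P\Phi+\int G\nabla v:\nabla(P\Phi)+\langle h,\Phi_3\rangle_\mu=0,\qquad\Phi\in\cV .
\end{equation}
The gravity term is exactly linear, and $\mu$ is never differentiated or inverted. Expanding the viscous term, we get
\begin{equation}\label{flat}
(\nabla V,\nabla\Phi)_{L^2}+\langle h,\Phi_3\rangle_\mu=-\cN[\Phi],\qquad
\cN[\Phi]=\int F_1:\nabla\Phi+(F_0+\br JP^Ta)\cdot\Phi,
\end{equation}
where, with $A$ standing for various smooth tensor-valued functions of $\nabla h$,
\begin{equation}\label{F}
F_1=A\,\nabla h\,\nabla V+A\,\nabla^2h\,V,\qquad F_0=A\,\nabla^2h\,\nabla V+A\,\nabla^2h\,\nabla^2h\,V .
\end{equation}

\subsection{Heuristics and method of proof}
If $\cN$ is neglected in \eqref{flat}, energy estimates give
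\[
\|h\|_{H^2}\lesssim1,\qquad \|h\|_\mu\lesssim t^{-1/2},\qquad \|\nabla V\|_{L^2}\lesssim t^{-1},
\]
whatever the measure $\mu\ge0$. The last rate is not integrable. For strictly decreasing profiles one improves it by propagating more vertical derivatives, but we have no such regularity when $\br$ jumps. Moreover $h$ need not decay away from $S$. The proof has three steps.

$\bullet$ We first show that $V$ itself is integrable in time, together with its tangential derivatives. For the porous media equation, Bianchini, Crin-Barat and Paicu \cite{BCP} close the energy estimates through an $L^1_t$ Lipschitz bound on the vertical velocity, obtained by an anisotropic decomposition in frequency. Here the corresponding bound comes from a time-dependent decomposition in the vertical variable. Near $S$ the functions $\nabla h$ and $V$ gain a power of $t$, and in the long gaps of $S$ the gradient $\nabla V$ does. Every term of $\cN$ then contains a factor with additional decay.

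$\bullet$ These estimates lose tangential derivatives, and we have no bound $\|\nabla u\|_{L^\infty}\lesssim1/t$ with which to run a standard high-order estimate. We show instead that control of $m$ tangential derivatives implies a bound $t^5$ on nearly $2m$ derivatives. The exponent does not depend on $m$. The argument is a finite-order version of Bony's paralinearization \cite{Bony}, combined with Alinhac's good unknown \cite{Ali}.

$\bullet$ Interpolation between the two bounds removes the loss of derivatives and closes the estimates. This coupling of low-order decay with high-order growth is related to the two-tier method of Guo and Tice \cite{GT}.

\section{Main results}
For integers $j,k\ge0$ we define
\[
\|f\|_{H^{j,k}}=\sum_{|\beta|\le k}\|\pa_x^\beta f\|_{H^j(\Omega)},\qquad H^{j,\infty}=\bigcap_kH^{j,k}.
\]
Initial data $(\rho_0,u_0)$ are called \emph{admissible} if
\[
\rho_0\circ\Theta_0=\br,\quad \Theta_0=(x,z+h_0),\quad h_0\in H^{2,\infty}\cap H^2_0,\quad \|\nabla h_0\|_{L^\infty}\le\tfrac12,
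\]
and $u_0\in\cV$ with $v_0=u_0\circ\Theta_0\in H^{1,\infty}$. They are \emph{balanced} if moreover $\int h_0\,dx=0$ for all $z$. In that case $\rho_0$ is a rearrangement of $\br$. Regular solutions are defined in Section \ref{sec:spaces}.

\begin{Def}\label{def:type}
Let $\br$ be non-increasing and let $S_0$ be the set of isolated points of $S$. We say that $\br$ is of \emph{finite type} $b>0$ if there is $c_*>0$ such that:
\begin{enumerate}
\item[(i)] each $z\in S_0$ has mass $\mu(\{z\})\ge c_*$ and lies at distance at least $c_*$ from the other points of $S\cup\{0,1\}$;
\item[(ii)] for all $z\in S\setminus S_0$ and $0<r\le1$,
\[
\iint_{[z-r,z+r]^2}|s-s'|^2\,d\mu(s)\,d\mu(s')\ge c_*r^b .
\]
\end{enumerate}
\end{Def}
Condition (i) only says that $S_0$ is finite.

\begin{Thm}[Asymptotic stability]\label{thm:main}
Let $\br$ be non-increasing and of finite type $b$, and put $\sigma=\frac1{20(b+1)}$. There are an integer $k$, depending only on $b$, and constants $\eps_0,C>0$, depending only on $b,c_*,\rho_\pm$, with the following property. If the data are admissible and balanced, and
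\begin{equation}\label{small}
\|h_0\|_{H^{2,k}}+\|v_0\|_{H^{1,k}}\le\eps\le\eps_0,
\end{equation}
then \eqref{INS} has a unique global regular solution. For $t\ge0$ it satisfies
\begin{equation}\label{res1}
\|h(t)\|_{H^{2,2}}+(1+t)\|u(t)\|_{H^1}+(1+t)^{1/2}\|\rho(t)-\br\|_{L^1}\le C\eps,
\end{equation}
and for $t\ge1$
\begin{equation}\label{res2}
t\,\|u(t)\|_{L^\infty}+\sup_{z\in S}\|h(t,\cdot,z)\|_{C^1(\T^2)}\le C\eps\,t^{-\sigma}.
\end{equation}
For admissible data that are not balanced, the same holds with $\br$ replaced by the decreasing rearrangement of $\rho_0$, the graphs being labeled by their mean height.
\end{Thm}

\begin{Rmq}[On the class of profiles]
Call $\br$ piecewise analytic if $[0,1]$ is a finite union of closed intervals on each of which $\br$ agrees, apart from the endpoints, with a function analytic on the closed interval. Every non-increasing profile of this kind has finite type. Indeed, for $z\in S\setminus S_0$, the interval $[z-r,z+r]$ contains an interval of length $\gtrsim r$ on which $|\br'|$ is bounded below by a fixed power of $r$. Staircases with any number of steps, mixed layers, and jumps between continuously stratified fluids are thus covered. So are H\"older singularities of power type and the Cantor staircase.
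\end{Rmq}

\begin{Cor}[Rayleigh's criterion]\label{cor}
A piecewise analytic profile attracts in $L^1$ the density of all sufficiently small balanced perturbations if and only if it is non-increasing.
\end{Cor}

\begin{Rmq}[Comparison with \cite{JZ,DGL,Park2,WTK}]
The theorem of \cite{JZ} allows rougher perturbations and general containers. Ours identifies the limit, gives strong convergence at a rate, and keeps the level surfaces uniformly regular. It also shows that each particle travels a finite distance. The condition $h_0\in H_0^2$ corresponds to the boundary conditions imposed on the density in \cite{DGL,Park2}. For the particular profiles of \cite{DGL,Park2,WTK}, those works give faster decay. Our $k$ is large and not optimized, but it counts horizontal derivatives only. We do not treat vacuum or a density-dependent viscosity. Two-dimensional flows are included as a special case.
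\end{Rmq}

We do not know whether Theorem \ref{thm:main} holds for profiles that are flat to infinite order. For those we have the following result, which is uniform in the profile.

\begin{Thm}[Arbitrary monotone profiles]\label{thm:all}
For every $p\ge1$ there are $k$, $\eps_0$ and $C$, depending only on $p$ and $\rho_\pm$, such that the following holds. For any non-increasing $\br$ and any balanced admissible data satisfying \eqref{small}, the regular solution exists on $[0,\eps^{-p}]$ and satisfies \eqref{res1} on that interval.
\end{Thm}

\begin{Thm}[Boussinesq and Stokes-transport systems]\label{thm:var}
Theorems \ref{thm:main} and \ref{thm:all} remain true if the inertial term in \eqref{INS} is replaced by $\pa_tu+u\cdot\nabla u$, or by $0$. In the second case no initial velocity is prescribed.
\end{Thm}

\section{Anisotropic spaces}\label{sec:spaces}

\subsection{Tangential derivatives}
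We use the commuting vector fields
\[
Z_0=t\pa_t,\qquad Z_1=\pa_{x_1},\qquad Z_2=\pa_{x_2},
\]
and, for a seminorm $\|\cdot\|_{\mathsf X}$ in the space variables, the notation
\[
\|f\|_{\mathsf X;n}=\sum_{|\alpha|\le n}\|Z^\alpha f\|_{\mathsf X}.
\]
Powers of $t$ can be moved in and out of these norms, up to constants. Our main functional is
\[
\cE_n(t)=\|h\|_{H^2;n}+t\|V\|_{H^1;n}+t^{1/2}\|h\|_{\mu;n}.
\]
The embeddings $H^1(\Omega)\subset L^\infty_zL^2_x$ and $H^2(\T^2)\subset L^\infty(\T^2)$ show that $H^{1,2}\subset L^\infty$ is an algebra, and that
\begin{equation}\label{prod}
\|f\|_\mu\lesssim\|f\|_{H^1},\qquad \|fg\|_{H^j}\lesssim\|f\|_{H^j}\|g\|_{H^{j,2}}\quad(j=1,2).
\end{equation}

A solution on $[0,T]$ is \emph{regular} if $\|\nabla h\|_{L^\infty}\le\frac12$ and, for all $\alpha$,
\[
Z^\alpha h\in L^\infty(0,T;H^2),\quad Z^\alpha v\in H^1(0,T;L^2)\cap L^2(0,T;H^2),\quad Z^\alpha q\in L^2(0,T;H^1).
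\]
For $t>0$ these functions are then smooth in time. By \eqref{kin}, the conditions $h\in H^2_0$ and $\int h\,dx=0$ are propagated. The next statement is proved in Appendix \ref{app:loc}.

\begin{Prop}[Solutions on a fixed time interval]\label{prop:loc}
Let $T_0\ge1$. Admissible data for which $\|h_0\|_{H^{2,2}}+\|v_0\|_{H^{1,2}}$ is small enough, in terms of $T_0$ and $\rho_\pm$, generate a unique regular solution on $[0,T_0]$. For each $n$ there is $k=k(n)$ such that, under \eqref{small} with $\eps_0$ small enough,
\[
\sup_{[0,T_0]}\big(\|h\|_{H^{2,2}}+\|v\|_{H^1}\big)+\sup_{[1,T_0]}\cE_n\le C(n,T_0,\rho_\pm)\,\eps .
\]
\end{Prop}

\subsection{Two technical results}
The finite type condition (ii) enters only through the following inequality.

\begin{Lem}[Traces on the support of $\mu$]\label{lem:trace}
Let $\br$ be of finite type $b$, and let $f\in H^2(0,1)$ take values in a Hilbert space. For $z\in S\setminus S_0$ and $0<r\le1$,
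\[
|f(z)|+|\pa_zf(z)|\lesssim r^{1/2}\|\pa_z^2f\|_{L^2}+r^{-b/2}\|f\|_{L^2(\mu)}.
\]
\end{Lem}
\begin{proof}
Let $B=[z-r,z+r]\cap[0,1]$ and $\varpi=r^{1/2}\|\pa_z^2f\|_{L^2}$. For $s,s'\in B$,
\[
|s-s'|\,(|\pa_zf(z)|-\varpi)_+\le|f(s)-f(s')|.
\]
Squaring and integrating against $\mu\otimes\mu$ gives
\[
c_*r^b(|\pa_zf(z)|-\varpi)_+^2\le4\mu(B)\|f\|^2_{L^2(\mu)},
\]
which bounds $\pa_zf(z)$. Finally, $\mu(B)^2\ge c_*r^b$ and
\[
|f(z)|\le\mu(B)^{-1/2}\|f\|_{L^2(\mu)}+|\pa_zf(z)|+\varpi .\qedhere
\]
\end{proof}

For a horizontal vector field $f$ we write $\cC f=(\pa_zf,-\dv_xf)$, which is divergence free. For $s>0$ and any pair $(h,V)$ with $V\in\cV$ and $\pa_th=V_3$, define an element of $\cV^*$ by
\[
\cF_s(h,V)[\Phi]=s^2\int\br J\,a\cdot P\Phi+s\int G\nabla v:\nabla(P\Phi)+\langle h,\Phi_3\rangle_\mu .
\]
Thus \eqref{weak} reads $\cF_1(h,V)=0$. By \eqref{prod}, $\cF_s$ is a smooth function of $(h,V,\pa_tV)\in H^{2,3}\times H^{1,3}\times H^{1,3}$ on the set where $J$ is positive.

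\begin{Lem}[Linearization in the good unknown]\label{lem:lin}
Let $(h,V)$ be a regular solution of $\cF_s(h,V)=0$. Let $(g,W)$ be smooth in $t>0$ with values in $(H^{2,\infty}\cap H_0^2)\times(H^{1,\infty}\cap\cV)$, and assume $\pa_tg=W_3$. Put
\[
Y=W-\cC(gv')\in\cV,\qquad U=PY .
\]
The derivative of $\cF_s$ in the direction $(g,W)$, evaluated on $\Phi\in\cV$, equals
\[
s^2\!\int\br\,(J\,DU+Y\cdot\nabla v)\cdot P\Phi+s\!\int G\nabla U:\nabla(P\Phi)+\iint g\,(e_3+s^2a)\cdot P\Phi\,dx\,d\mu .
\]
\end{Lem}
\begin{proof}
Denote this directional derivative by a dot, and set $f^E=\dot f-gJ^{-1}\pa_zf$. Differentiating $V=P^{-1}v$ and using $\dv V=0$ gives $W=P^{-1}v^E+\cC(gv')$. Hence $v^E=U$.

Let $\omega=J^{-1}\pa_zv$. Since $Dg=Y_3-g\dv_xv'$ and $DJ=-J\dv_xv'$,
\[
D(g\omega)=Y_3\,\omega+gJ^{-1}\pa_za-g\,\omega'\cdot\nabla_xv .
\]
Inserting $\dot v=U+g\omega$ in $\dot a=D\dot v+\dot v'\cdot\nabla_xv$, we obtain $Ja^E=J\,DU+Y\cdot\nabla v$.

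Now fix a smooth $w\in\cV$ and take $\Phi=P^{-1}(w\circ\Theta)$. For any pair $(h,V)$,
\[
\cF_s(h,V)[\Phi]=\int\br J(s^2a+e_3)\cdot(w\circ\Theta)-s\int Jv\cdot(\Delta w)\circ\Theta .
\]
The field $\Phi\in\cV$ depends differentiably on $h$. Its variation does not contribute, because $\cF_s(h,V)=0$. For smooth $\psi$, the variation of $Jf\,\psi\circ\Theta$ is
\[
Jf^E\,\psi\circ\Theta+\pa_z(gf\,\psi\circ\Theta).
\]
The last term integrates to zero against $1$, and to $\iint gf\,\psi\circ\Theta\,dx\,d\mu$ against $\br$. This proves the formula for the fields $\Phi$ just considered, and they are dense in $\cV$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We begin with balanced data. Let $m\ge100$ be an integer to be fixed later, and put $n=m-10$. Consider a regular solution on $[0,T]$, with $T\ge t_0\ge2$, such that
\begin{equation}\label{H}
\cE_m\le\eta\ \text{ on }[1,T],\qquad \cE_{2m}\le\eta\ \text{ on }[1,t_0].
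\end{equation}
Throughout, $t_0$ is large and $\eta$ is small in terms of $m$ and the profile. Implicit constants may depend on $m$ and the profile, \emph{but not on $t_0$, $\eta$ or $T$}.

The embeddings of Section \ref{sec:spaces} give, on $[1,T]$,
\begin{equation}\label{low}
\begin{aligned}
\|\nabla h\|_{L^\infty;m-2}+\|\nabla^2h\|_{L^2_zL^\infty_x;m-2}&\lesssim\eta,\\
\|(V,v)\|_{L^\infty;m-2}+\|\nabla(V,v)\|_{L^2_zL^\infty_x;m-2}&\lesssim\eta t^{-1},\\
t^2\|a\|_{L^\infty;m-3}+t^{1/2}\|\nabla_xh\|_{L^2(\mu;L^\infty_x);m-3}&\lesssim\eta .
\end{aligned}
\end{equation}
We shall also need a bound with no decay on second derivatives of $v$. Write \eqref{strong} as
\[
-\Delta v+\nabla q=-\br J(a+e_3)+\dv((G-I)\nabla v)+(I-P^{-T})\nabla q,
\]
with $\dv v=(I-P^{-T}):\nabla v$. Apply $Z^\alpha$ for $|\alpha|\le m-3$, and use Lemma \ref{lem:stokes}. By \eqref{prod}, the terms containing $G-I$ or $I-P^{-T}$ carry a factor $\eta$ and are absorbed. Therefore
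\begin{equation}\label{H2}
\|v\|_{H^2;m-3}\lesssim1 .
\end{equation}

\subsection{I. Integrable decay of the velocity}
Let $\Sigma=(S\setminus S_0)\cup\{0,1\}$, a closed set. For $\tau\in[t_0,T]$ put
\[
r=\tau^{-10\sigma},\qquad \ell=\tau^{-2\sigma}.
\]
We take $t_0$ so large that $r\le\ell\le\min(c_*,\frac12)$. A \emph{long gap} is a component $I$ of $[0,1]\setminus\Sigma$ of length at least $\ell$. Let $\Omega_\tau$ be the union of the sets $\T^2\times I$ over the long gaps, and let $\Omega_\tau^c=\Omega\setminus\Omega_\tau$.

\begin{Prop}\label{prop:decay}
If $\br$ is of finite type $b$, then for $t\in[\tau/2,\tau]$,
\begin{equation}\label{gain}
\|(h,\nabla h)\|_{L^\infty_zL^2_x(\Omega^c_\tau);n}+t\|V\|_{L^\infty_zL^2_x;n}+t\|\nabla V\|_{L^2(\Omega_\tau);n}\lesssim\eta\,\tau^{-\sigma}.
\end{equation}
\end{Prop}

\begin{proof}
\textbf{i) The displacement on $S$.}
Apply Lemma \ref{lem:trace} to $Z^\alpha h$ with radius $r^2$. Our choice of $\sigma$ gives $r^{-b}\tau^{-1/2}=r$. Using also $h\in H^2_0$ at the walls, and Definition \ref{def:type}(i) on $S_0$, we get
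\begin{equation}\label{hS}
\|(h,\pa_zh)(z)\|_{L^2_x;m}\lesssim\eta r\quad(z\in\Sigma),\qquad \|h(z)\|_{L^2_x;m}\lesssim\eta r\quad(z\in S_0).
\end{equation}
Since $tV_3=Z_0h$ and $t\dv_xV'=-Z_0\pa_zh$, it follows that
\begin{equation}\label{VS}
\begin{aligned}
\|V_3(z)\|_{L^2_x;m-1}&\lesssim\eta r/t\quad(z\in\Sigma\cup S_0),\\
\|\dv_xV'(z)\|_{L^2_x;m-1}&\lesssim\eta r/t\quad(z\in\Sigma).
\end{aligned}
\end{equation}

\textbf{ii) The horizontal velocity on $\Sigma$.}
We claim that
\begin{equation}\label{VSigma}
\|V(z)\|_{L^2_x;m-3}\lesssim\eta r^{1/2}/t\qquad(z\in\Sigma).
\end{equation}
In view of \eqref{VS}, it suffices to bound the curl and the mean of $V'(z)$ on $\T^2$. Gravity forces neither of them.

Let $\zeta=(\pa_1u_2-\pa_2u_1)\circ\Theta\in H^1_0$. The horizontal curl of the momentum equation gives
\[
\dv(G\nabla\zeta)=\dv\big(\br\,P^{-1}(a_2,-a_1,0)\big).
\]
Apply $Z^\alpha$, test with $Z^\alpha\zeta$ and absorb the commutators by \eqref{low}. This yields $\|\zeta\|_{H^1;m-3}\lesssim\eta t^{-2}$.

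Fix $z\in\Sigma$. Choose $\psi\in C_c^\infty((0,1)\cap(z-r,z+r))$ with $\int\psi=1$ and $|\psi^{(j)}|\lesssim r^{-1-j}$. Define
\[
K(t,x,\xi)=J(t,x,\xi)\,\psi(\xi+h(t,x,\xi)),\qquad M=\int_0^1\psi(y)\,u'\,dy=\int_0^1K\,v'\,d\xi .
\]
Note that $\int K\,d\xi=1$. By \eqref{hS} we have $|h(t,x,z)|\le r$. As $J\ge\frac12$, the support of $K$ lies in the strip $|\xi-z|\le4r$. In this strip $|Z^\alpha h|\lesssim\eta r$ for $|\alpha|\le m-2$, by \eqref{hS} and \eqref{low}. The chain rule then gives
\[
|Z^\alpha K|\lesssim r^{-1}\mathbf 1_{|\xi-z|\le4r},\qquad|\alpha|\le m-2 .
\]
We have
\[
M-V'(z)=\int K\,\big(v'(\xi)-v'(z)\big)\,d\xi-\pa_zh(z)\,v'(z),\qquad \curl_xM=\int K\zeta\,d\xi .
\]
Consequently
\[
\|M-V'(z)\|_{L^2_x;m-2}\lesssim\eta r^{1/2}/t,\qquad \|\curl_xM\|_{L^2_x;m-3}\lesssim\eta t^{-2}.
\]

For the mean, solve $\varphi''=\psi$ with $\varphi(0)=\varphi(1)=0$. Testing the momentum equation with $\varphi(y)e_1$ and $\varphi(y)e_2$ gives
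\[
\int_{\T^2}M\,dx=\int_\Omega\br J\,a'\,\varphi(\xi+h)\,dx\,d\xi .
\]
The functions $Z^\alpha[\varphi(\xi+h)]$, $|\alpha|\le m-3$, are bounded. Indeed, $\varphi$ and $\varphi'$ are bounded. For $j\ge2$, the function $\varphi^{(j)}(\xi+h)=O(r^{1-j})$ is supported in the strip, where it multiplies $j$ factors of size $O(r)$. Hence the mean of $M$ and its derivatives of order at most $m-3$ are $O(\eta t^{-2})$. This proves \eqref{VSigma}.

\textbf{iii) The long gaps.}
Let $I=(z_-,z_+)$ be a long gap. The points $z_j$ of $\{z_\pm\}\cup(S_0\cap I)$ are $\ell$-separated, and there are at most $2+1/c_*$ of them. Take $\theta\in C_c^\infty(-\frac12,\frac12)$ equal to $1$ near $0$. Since $V_3$ has zero horizontal mean, we may define
\[
V^\flat=\cC\sum_j\theta\Big(\frac{z-z_j}{\ell}\Big)\Big[-\nabla_x\Delta_x^{-1}V_3(z_j)+\mathbf 1_{z_j\in\{z_\pm\}}(z-z_j)V'(z_j)\Big].
\]
This field is divergence free. It equals $V$ at $z_\pm$, and $V^\flat_3=V_3$ at every $z_j$. By \eqref{VS} and \eqref{VSigma},
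\[
\|V^\flat\|_{H^1(\T^2\times I);n}\lesssim\kappa:=\eta\,\ell^{-3/2}r^{1/2}/t .
\]
For $|\alpha|\le n$, the field $\Phi=\mathbf 1_I\,Z^\alpha(V-V^\flat)$ belongs to $\cV$, and $\Phi_3=0$ on $S$. Apply $Z^\alpha$ to \eqref{flat} and test with $\Phi$. The gravity term vanishes.

Put $N=\|\nabla V\|_{L^2(\T^2\times I);n}$. By \eqref{VSigma} at $z_-$, we have $\sup_{z\in I}\|V(z)\|_{L^2_x;n}\lesssim N+\kappa$. We estimate $F_1$ in $L^2$, $F_0$ in $L^1_zL^2_x$ and $\Phi$ in $L^\infty_zL^2_x$. By \eqref{F} and \eqref{low},
\[
|(Z^\alpha\cN)[\Phi]|\lesssim\big(\eta(N+\kappa)+\eta t^{-2}\big)\|\nabla\Phi\|_{L^2}.
\]
Summing over $\alpha$ gives $N^2\lesssim N\kappa+\kappa^2+\eta N^2$, so that $N\lesssim\kappa$. There are at most $1/\ell$ long gaps. Therefore
\[
t\|\nabla V\|_{L^2(\Omega_\tau);n}+t\|V\|_{L^\infty_zL^2_x(\Omega_\tau);n}\lesssim\eta\,\ell^{-2}r^{1/2}=\eta\tau^{-\sigma}.
\]

\textbf{iv) The remaining heights.}
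Any other height is within distance $\ell$ of $\Sigma$. Over this distance, $h$, $\nabla h$ and $tV$ vary by $O(\eta\ell^{1/2})=O(\eta\tau^{-\sigma})$ in $\|\cdot\|_{L^2_x;n}$, by \eqref{H}. We conclude with \eqref{hS} and \eqref{VSigma}.
\end{proof}

\subsection{II. Control of the high derivatives}
This step does not use the finite type condition.

\begin{Prop}\label{prop:high}
For any non-increasing profile, \eqref{H} implies
\[
\|h\|_{H^2;2n-3}+t\|V\|_{H^1;2n-3}\lesssim\eta\,t^5\qquad\text{on }[1,T].
\]
\end{Prop}

\begin{proof}
By \eqref{H} we only need to consider $t\ge t_0$ and derivatives of order greater than $n$.

\textbf{i) The equations for the good unknowns.}
For $\lambda=(\lambda_0,\lambda')\in\R\times\R^2$ put $s=e^{-\lambda_0}$ and
\[
(h_\lambda,V_\lambda)(t,x,z)=(h,e^{\lambda_0}V)(e^{\lambda_0}t,x+\lambda',z).
\]
Then $\cF_s(h_\lambda,V_\lambda)=0$, and
\[
\pa_\lambda^\alpha(h_\lambda,V_\lambda)|_{\lambda=0}=\big(Z^\alpha h,\;t^{-1}Z^\alpha(tV)\big).
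\]
Let $(h^\lambda,V^\lambda)$ be the Taylor polynomial of degree $n$ of $(h_\lambda,V_\lambda)$ at $\lambda=0$. Let $(g^\lambda,W^\lambda)=O(|\lambda|^{n+1})$ be the remainder. Both pairs satisfy the linear relation $\pa_th=V_3$. Taylor's formula for $\cF_s$ gives
\begin{equation}\label{taylor}
\cF_s'(h_\lambda,V_\lambda)(g^\lambda,W^\lambda)=-\cF_s(h^\lambda,V^\lambda)+O(|\lambda|^{2n+2})\qquad\text{in }\cV^* .
\end{equation}
We express the left-hand side by Lemma \ref{lem:lin}, in terms of $g^\lambda$ and $Y^\lambda=W^\lambda-\cC(g^\lambda v_\lambda')$. Here $v_\lambda$ is the velocity associated with $(h_\lambda,V_\lambda)$. The $\lambda$-derivatives of $g^\lambda$ and $Y^\lambda$ at $0$ vanish up to order $n$.

In the rest of the proof, $\alpha$ and $\beta$ range over multi-indices of length in $(n,2n]$. The derivatives of order $\alpha$ are $g_\alpha=Z^\alpha h$ and $Y_\alpha\in\cV$, where
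\begin{equation}\label{Y}
tY_\alpha=Z^\alpha(tV)-\sum_{\beta\le\alpha}\binom\alpha\beta\cC\big(g_\beta\,Z^{\alpha-\beta}(tv')\big).
\end{equation}
Since $|\alpha-\beta|<n$, all coefficients below are controlled by \eqref{low} and \eqref{H2}. The third component of \eqref{Y} is the transport system
\begin{equation}\label{tr}
\pa_tg_\alpha+\sum_{\beta\le\alpha}\binom\alpha\beta\dv_x\big(g_\beta\,t^{-1}Z^{\alpha-\beta}(tv')\big)=Y_{\alpha,3}.
\end{equation}
Let $\mathbf 1_i$ be the $i$-th unit multi-index. For $|\alpha|<2n$, Pascal's rule gives
\[
Z_i(tY_\alpha)-tY_{\alpha+\mathbf 1_i}=\sum_{\gamma\le\alpha,\ |\gamma|=n}\binom\alpha\gamma\cC\big(Z_iZ^\gamma h\;Z^{\alpha-\gamma}(tv')\big).
\]
By \eqref{prod}, \eqref{H} and \eqref{H2},
\begin{equation}\label{pascal}
\|Z_i(tY_\alpha)-tY_{\alpha+\mathbf 1_i}\|_{H^1}\lesssim\eta t .
\end{equation}

Apply $\pa_\lambda^\alpha$ to \eqref{taylor} at $\lambda=0$. With $U_\alpha=PY_\alpha$ we obtain
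\begin{equation}\label{top}
\int\br J\,DU_\alpha\cdot P\Phi+\int G\nabla U_\alpha:\nabla(P\Phi)+\langle g_\alpha,\Phi_3\rangle_\mu=\cK_\alpha[\Phi].
\end{equation}
We claim that
\begin{equation}\label{K}
\|\cK_\alpha\|_{\cV^*}\lesssim\sum_{\beta<\alpha}\|Y_\beta\|_{H^1}+\frac1t\sum_{|\beta|\le|\alpha|}\|Y_\beta\|_{H^1}+\frac\eta{\sqrt t}\sum_{\beta\le\alpha}\|g_\beta\|_\mu+\frac\eta t .
\end{equation}
There are four kinds of terms in $\cK_\alpha$.
\begin{itemize}
\item The derivative of $\cF_s(h^\lambda,V^\lambda)$. Its gravity part is a polynomial of degree $n$ in $\lambda$ and disappears. The rest contains only the Taylor coefficients of order at most $n$, and each term has a velocity factor. By \eqref{low} it is $O(\eta/t)$.
\item The viscous commutators. By \eqref{prod} they give the first sum.
\item The remaining inertial terms. Those containing $\pa_tY_\beta$ have $\beta<\alpha$, and by \eqref{pascal}
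\[
\|\pa_tY_\beta\|_{L^2}\lesssim t^{-1}\big(\|Y_{\beta+\mathbf 1_0}\|_{L^2}+\|Y_\beta\|_{L^2}+\eta\big).
\]
The others contain a tangential derivative of $v$, $\nabla v$ or $\pa_tP$, and are bounded by $\eta t^{-1}\|Y_\beta\|_{H^1}$ with $\beta\le\alpha$.
\item The remaining gravity terms. We have
\[
(e_3+s^2a)\cdot P\Phi-\Phi_3=J^{-1}\nabla_xh\cdot\Phi'+s^2a\cdot P\Phi .
\]
The coefficients of $\Phi$ and their derivatives are $O(\eta t^{-1/2})$ in $L^2(\mu;L^\infty_x)$, while $\Phi\in L^\infty_zL^2_x$. This gives the third sum.
\end{itemize}

\textbf{ii) The energy estimate.}
Take $\Phi=Y_\alpha$ in \eqref{top} and put
\[
E_\alpha=\int\br J|U_\alpha|^2+\|g_\alpha\|_\mu^2 .
\]
By \eqref{kin}, the first term of \eqref{top} is $\frac12\frac d{dt}\int\br J|U_\alpha|^2$. The second is $\gtrsim\|Y_\alpha\|_{H^1}^2$. In the third we insert \eqref{tr}. We integrate by parts in $x$ when $\beta=\alpha$, and use $\pa_{x_i}g_\beta=g_{\beta+\mathbf 1_i}$ when $\beta<\alpha$. With \eqref{K}, this gives
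\[
\frac{dE_\alpha}{dt}+c\|Y_\alpha\|_{H^1}^2\lesssim\sum_{\beta<\alpha}\|Y_\beta\|_{H^1}^2+\sum_{|\beta|\le|\alpha|}\Big(\frac{\|Y_\beta\|^2_{H^1}}{t^2}+\frac\eta tE_\beta\Big)+\frac{\eta^2}{t^2}.
\]
Let $E=\sum\nu^{|\alpha|}E_\alpha$, with a fixed $\nu>0$ so small that the first sum on the right is absorbed. For $t_0$ large and $\eta$ small,
\[
\frac{dE}{dt}+c\sum_\alpha\|Y_\alpha\|^2_{H^1}\le\frac Et+\frac{C\eta^2}{t^2}.
\]
By \eqref{H}, \eqref{H2} and \eqref{Y}, we have $E(t_0)\lesssim\eta^2$. Hence $E(t)+\int_{t_0}^t\sum\|Y_\alpha\|_{H^1}^2\lesssim\eta^2t$, and by Cauchy--Schwarz
\begin{equation}\label{YL1}
\int_{t_0}^t\sum_\alpha\|Y_\alpha\|_{H^1}\,dt'\lesssim\eta t .
\end{equation}

\textbf{iii) The vertical derivatives.}
For $j=0,1,2$ let
\[
N_j=\sum_{|\alpha|\le2n-j}\|\pa_z^jg_\alpha\|_{L^2}.
\]
Apply $\pa_z^j$ to \eqref{tr} and estimate in $L^2$. The terms in which all $j$ vertical derivatives fall on $g_\beta$ are handled as above, and contribute $C\eta t^{-1}N_j$.

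By \eqref{H2}, the tangential derivatives of $\pa_zv$ that occur are bounded in $L^\infty$, and those of $\pa_z^2v$ are bounded in $L^2_zL^\infty_x$. The latter multiply $g_\beta$ or $\nabla_xg_\beta$, whose $L^\infty_zL^2_x$ norms are at most $CN_1$. So the other transport terms contribute $C\sum_{i<j}N_i$.

For the source when $j=2$ we use $\pa_z^2Y_{\alpha,3}=-\pa_z\dv_xY'_\alpha$ and \eqref{pascal}. Altogether, for small $\eta$,
\[
\frac{dN_j}{dt}\le\frac{N_j}t+C\Big(\sum_{i<j}N_i+\sum_\alpha\|Y_\alpha\|_{H^1}+\eta\Big).
\]
With \eqref{YL1} we get successively $N_j\lesssim\eta t^{2+j}$. Thus $\|g_\alpha\|_{H^2}\lesssim\eta t^4$ for $|\alpha|\le2n-2$. For such $\alpha$, \eqref{Y} and \eqref{prod} give
\[
t^{-1}\|Z^\alpha(tV)\|_{H^1}\lesssim\|Y_\alpha\|_{H^1}+\eta t^4 .
\]
Finally, for $|\alpha|\le2n-3$ we integrate $\pa_tZ^\alpha(tV)=t^{-1}Z^{\alpha+\mathbf 1_0}(tV)$ from $t_0$ and use \eqref{YL1}.
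\end{proof}

\subsection{III. Control of $\cE_m(t)$}
Let
\[
\vartheta=\frac{12}{m-13},\qquad \delta=6\vartheta,
\]
so that $m+2=(1-\vartheta)n+\vartheta(2n-3)$. We now fix $m$, depending only on $b$, so that $\delta\le\sigma/4$.

\begin{Prop}\label{prop:close}
If $\br$ is of finite type $b$, then for $t\in[t_0,T]$,
\[
\cE_m(t)^2\le C_0\big(\cE_{m+1}(t_0)^2+\eta^3+\eta^2t_0^{-1/2}\big),
\]
with $C_0$ independent of $t_0$, $\eta$ and $T$.
\end{Prop}

\begin{proof}
\textbf{i) Interpolation.}
Apply Lemma \ref{lem:int} on $[\tau/2,\tau]$, between the orders $n$ and $2n-3$. We use Proposition \ref{prop:high} at the upper end, and \eqref{H} or \eqref{gain} at the lower end. Taking then $\tau=t$, we find
\begin{align}
\|h\|_{H^2;m+2}+t\|V\|_{H^1;m+2}&\lesssim\eta t^{\delta},\label{i1}\\
\|(h,\nabla h)\|_{L^\infty_zL^2_x(\Omega_t^c);m+2}+t\|V\|_{L^\infty_zL^2_x;m+2}+t\|\nabla V\|_{L^2(\Omega_t);m+2}&\lesssim\eta t^{\delta-\sigma}.\label{i2}
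\end{align}

\textbf{ii) The nonlinear terms.}
Introduce the displacement field
\[
\chi=(-\nabla_x\Delta_x^{-1}\pa_zh,\;h).
\]
It belongs to $\cV$, because $h\in H^2_0$ has zero horizontal mean. Let $\Phi$ be $Z^\gamma\chi$ or $Z^\gamma(tV)$, with $|\gamma|\le m+1$. By \eqref{i1} and \eqref{i2},
\[
\|\Phi\|_{H^1}\lesssim\eta t^\delta,\qquad\|\Phi\|_{L^\infty_zL^2_x(\Omega_t^c)}\lesssim\eta t^{\delta-\sigma}.
\]
We claim that, for $|\alpha|\le m+1$,
\begin{equation}\label{NL}
|(Z^\alpha\cN)[\Phi]|\lesssim t^{-1}\Lambda(t),\qquad\Lambda(t):=t^{2\delta}\big(\eta^3t^{-\sigma}+\eta^2t^{-1}\big).
\end{equation}
Expand $Z^\alpha\cN$ by Leibniz' rule, writing $a=t^{-1}Z_0v+v'\cdot\nabla_xv$. Each product carries at most $m+2$ tangential derivatives, so at most one factor carries more than $n-2$. We measure the factor of highest order in $L^2_x$, by \eqref{i1} or \eqref{i2}. The other factors are measured in $L^\infty_x$, by \eqref{H} or \eqref{gain}, with no loss. The total loss, including that of $\Phi$, is $t^{2\delta}$.

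The inertial term is then $O(\eta^2t^{-2+2\delta})$. Each term coming from \eqref{F} is at least cubic, and has one factor that gains $t^{-\sigma}$:
\begin{itemize}
\item in $A\,\nabla h\,\nabla V\,\nabla\Phi$, it is $\nabla V$ on $\Omega_t$ and $\nabla h$ on $\Omega_t^c$;
\item in $A\,\nabla^2h\,\nabla V\,\Phi$, it is $\nabla V$ on $\Omega_t$ and $\Phi$ on $\Omega_t^c$;
\item in $A\,\nabla^2h\,V\,\nabla\Phi$ and $A\,\nabla^2h\,\nabla^2h\,V\,\Phi$, it is $V$.
\end{itemize}
In every case two factors are taken in $L^2_z$ and the others in $L^\infty_z$. This proves \eqref{NL}.

\textbf{iii) The time-weighted estimates.}
Fix a horizontal multi-index $\beta$. For $j+|\beta|\le m+1$ write $f_j=\pa_t^j\pa_x^\beta f$, and set
\[
\mathsf e_{2j}=\|\nabla\chi_j\|_{L^2}^2,\qquad \mathsf e_{2j+1}=\mathsf d_{2j}=\|h_j\|_\mu^2,\qquad \mathsf d_{2j+1}=\|\nabla V_j\|_{L^2}^2 .
\]
The field $V-\pa_t\chi$ is horizontal and has zero horizontal divergence, whereas $\chi'$ is a horizontal gradient. Therefore
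\[
(\nabla V_j,\nabla\chi_j)_{L^2}=\tfrac12\dot{\mathsf e}_{2j},\qquad \mathsf e_{2j+2}\le\mathsf d_{2j+1},
\]
where the dot is now the time derivative. Moreover $\langle h_j,V_{j,3}\rangle_\mu=\frac12\dot{\mathsf e}_{2j+1}$ by \eqref{kin}.

Apply $\pa_t^j\pa_x^\beta$ to \eqref{flat}, and test with $\chi_j$ and with $V_j$. Since $t^j\pa_t^j$ is a polynomial in $Z_0$, \eqref{NL} gives
\[
\frac d{dt}(t^i\mathsf e_i)+2t^i\mathsf d_i\le i\,t^{i-1}\mathsf d_{i-1}+Ct^{-1}\Lambda(t),\qquad0\le i\le2(m+1-|\beta|)+1 .
\]
The first term on the right is absent when $i=0$. By induction on $i$,
\begin{equation}\label{chain}
t^i\mathsf e_i(t)+\int_{t_0}^t(t')^i\mathsf d_i\,dt'\lesssim\cE_{m+1}(t_0)^2+\int_{t_0}^t\Lambda(t')\frac{dt'}{t'} .
\end{equation}

The right-hand side of \eqref{chain} bounds $\cE_m(t)^2$, up to a constant. This is immediate for $t\|h\|_{\mu;m}^2$. For $\|h\|_{H^2;m}$ we use $\nabla h=(\nabla_x\chi_3,-\dv_x\chi')$. For $t\|V\|_{H^1;m}$ we integrate
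\[
\frac d{dt}\big(t^{2j+2}\mathsf d_{2j+1}\big)\lesssim t^{2j+1}\mathsf d_{2j+1}+t^{2j+3}\mathsf d_{2j+3},\qquad j+|\beta|\le m .
\]
Finally, since $2\delta\le\sigma/2<1/2$, the integral of $\Lambda/t$ is $O(\eta^3+\eta^2t_0^{-1/2})$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm:main}}
Fix $t_0$ large and $\eta_0$ small, so that the preceding propositions apply for $\eta\le\eta_0$ and
\[
C_0(\eta_0+t_0^{-1/2})\le\tfrac18 .
\]
Proposition \ref{prop:loc}, with $T_0=t_0+1$ and $k=k(2m)$, gives $\cE_{2m}\le C_1\eps$ on $[1,T_0]$. Put $\eta=C_1\sqrt{8(C_0+1)}\,\eps$, and take $\eps_0$ so small that $\eta\le\eta_0$.

As long as \eqref{H} holds, Proposition \ref{prop:close} improves its first inequality to $\cE_m\le\eta/2$. Moreover $\cE_m$ controls $\|h\|_{H^{2,2}}+\|v\|_{H^{1,2}}$. Hence, for $\eps_0$ small, we can restart at time $T-\frac12$ by Proposition \ref{prop:loc}, and uniqueness on the overlap extends the regular solution beyond $T$. By continuity the solution is global, and $\cE_m\le\eta$ on $[1,\infty)$.

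Since $\rho(t,x,y)=\br(1^-)+\int\mathbf 1_{y<z+h(t,x,z)}\,d\mu(z)$, we have
\[
\|\rho-\br\|_{L^1}\le\iint|h|\,dx\,d\mu\lesssim\|h\|_\mu .
\]
This gives \eqref{res1}. Estimate \eqref{res2} follows from \eqref{gain}, \eqref{hS} and Sobolev embedding in $x$. On $[0,t_0]$ both estimates come from Proposition \ref{prop:loc}.

For data that are not balanced, let $\phi(z)=z+\int h_0\,dx$. This is an $H^2$ diffeomorphism of $[0,1]$ with $|\phi'-1|\lesssim\eps$. Define
\[
\rho^*=\br\circ\phi^{-1},\qquad h_0^*(x,\phi(z))=z+h_0(x,z)-\phi(z).
\]
The data are admissible and balanced relative to $\rho^*$, with displacement $h_0^*$ and size $O(\eps)$. In particular $\rho^*$ is the decreasing rearrangement of $\rho_0$. It has finite type $b$, with $c_*$ changed by a factor depending only on $b$. The balanced case therefore applies. \qed

\section{Proofs of the other results}

\subsection{Proof of Theorem \ref{thm:all}}
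Proposition \ref{prop:high}, and hence \eqref{i1}, hold for every non-increasing profile. Their constants depend only on $m$ and $\rho_\pm$. Choose $m$ so that $\delta\le1/(4p)$.

Without \eqref{gain} and \eqref{i2}, the proof of \eqref{NL} gives the same bound with $\sigma=0$. For $T\le\eps^{-p}$, \eqref{chain} then yields
\[
\cE_m(t)^2\le C_0\big(\cE_{m+1}(t_0)^2+\eta^3\eps^{-1/2}+\eta^2t_0^{-1/2}\big).
\]
Since $\eta$ is a fixed multiple of $\eps$, the factor $\eta\eps^{-1/2}$ tends to $0$ with $\eps$. The continuity argument closes as before on $[0,\eps^{-p}]$. \qed

\subsection{Proof of Corollary \ref{cor}}
Sufficiency is Theorem \ref{thm:main}. If $\br$ is not non-increasing, the signed measure $\mu$ is not nonnegative. So there is $\varphi\in C_c^\infty(0,1)$ with $\int\varphi^2d\mu<0$. Take $u_0=0$ and $h_0=\eps\varphi(z)\cos2\pi x_1$. Changing variables and integrating by parts,
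\[
\int_\Omega(\rho_0-\br)\,y=\frac12\iint h_0^2\,dx\,d\mu=-c\eps^2,\qquad c>0 .
\]
For any solution satisfying the energy inequality, the quantity $\int\frac12\rho|u|^2+\rho y$ never exceeds its initial value. Hence $\|\rho(t)-\br\|_{L^1}\ge c\eps^2$ for all $t$. \qed

\subsection{Proof of Theorem \ref{thm:var}}
Replace $\br$ by the constant $1$ or $0$ wherever it multiplies an inertial term. In Lemma \ref{lem:lin} the term $s^2g\,a$ then disappears, since it comes from differentiating this coefficient. In the a priori estimates we used only that the coefficient is a bounded nonnegative function of $z$. Its lower bound was needed only in Appendix \ref{app:loc}. This settles the Boussinesq case.

For the Stokes-transport system, in Appendix \ref{app:loc} we drop the initial condition on $w$. We take $w$, $q$ and the right-hand sides continuous in time, with values in the same spaces as there. The linearized operator is the stationary Stokes operator plus a Volterra term, and is invertible by Lemma \ref{lem:stokes}. In the definition of a regular solution, the requirement on the velocity becomes $Z^\alpha v\in L^\infty(0,T;H^2)$. The rest is unchanged. \qed

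\appendix

\section{Proof of Proposition \ref{prop:loc}}\label{app:loc}
We use Lagrangian coordinates, as in \cite{DM}, and obtain tangential regularity by the parameter trick of Angenent \cite{Ang}.

\textbf{i) The setting.}
Let $I=(0,2T_0)$ and
\[
\mathbb E=H^1(I;H^{0,2})\cap L^2(I;H^{2,2}\cap H^1_0)\subset C(\overline I;H^{1,2}).
\]
Let $\mathbb G$ be the space of $\gamma\in L^2(I;H^{1,2})$ of zero spatial mean such that $\pa_t\pa_x^\beta\gamma\in L^2(I;(H^1)^*)$ for $|\beta|\le2$.

Let $\mathcal R\gamma$ be the velocity given by Lemma \ref{lem:stokes} with $f=0$ and divergence $\gamma$. The operator $\mathcal R$ is also bounded from $(H^1)^*$ to $L^2$. Indeed, if $(\Phi,\pi)$ solves the Stokes problem with force $f$ and zero divergence, then $\int\mathcal R\gamma\cdot f=-\int\gamma\pi$. Thus $\mathcal R$ maps $\mathbb G$ to $\mathbb E$. The operator $\Pi=1-\mathcal R\dv$ projects $H^1_0$ onto $\cV$.

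For $w\in\mathbb E$ and $s$ close to $1$ put
\[
X=\Theta_0+s^{-1}\int_0^tw,\qquad \mathsf j=\det\nabla X,\qquad B=\mathsf j\,\nabla X^{-1}.
\]
We look for $w\in\mathbb E$ and $\pi\in L^2(I;H^{1,2}/\R)$ such that
\begin{equation}\label{lag}
\begin{gathered}
s\br\,\mathsf j\,\pa_tw-\dv(\mathsf j^{-1}BB^T\nabla w)+B^T\nabla\pi+\br\,\mathsf j\,e_3=0,\\
\dv(Bw)=0,\qquad\Pi(w(0)-v_0)=0 .
\end{gathered}
\end{equation}
For $s=1$ this is \eqref{INS}, with $w=u\circ X$ and $\pi=p\circ X$. To see that the initial condition is recovered, note that $\dv(B(0)v_0)=0$ for admissible data. So $e=w(0)-v_0$ satisfies $e=\mathcal R\dv((1-B(0))e)$. By \eqref{prod} this forces $e=0$ when $h_0$ is small.

\textbf{ii) Existence and uniqueness.}
We have $\nabla X\in H^1(I;H^{1,2})$, and $H^{1,2}$ is an algebra that multiplies $H^{0,2}$. Moreover $\dv(Bw)=B^T:\nabla w$ and $\pa_t(Bw)\in L^2(I;H^{0,2})$. Hence the left-hand sides of \eqref{lag} define a smooth map of $(w,\pi,s,h_0,v_0)$ near the hydrostatic state, with values in
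\[
L^2(I;H^{0,2})\times\mathbb G\times(\cV\cap H^{1,2}).
\]
Its derivative in $(w,\pi)$ at that state, for $s=1$, is
\[
(w,\pi)\longmapsto\Big(\br\,\pa_tw-\Delta w+\nabla\pi+\br\,\nabla\!\int_0^tw_3,\ \ \dv w,\ \ \Pi w(0)\Big).
\]
This is an isomorphism. Subtracting $\mathcal R\gamma$ reduces the problem to zero divergence. Without the integral term, the Galerkin method, the multiplier $\pa_tw$ and Lemma \ref{lem:stokes} give a unique solution, with bounds depending only on $\rho_\pm$ and $T_0$. Horizontal derivatives commute with the operator. The integral term is a Volterra perturbation and is handled by Gronwall's lemma.

The implicit function theorem yields a small solution $\mathcal W(s,h_0,v_0)$. It depends smoothly on its arguments, and its velocity vanishes for zero data. The linear estimate holds on every subinterval $(0,T')$ and gives uniqueness among small solutions there. Any solution in $\mathbb E$ that agrees with ours up to some time remains small slightly beyond that time. Uniqueness in $\mathbb E$ follows.

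\textbf{iii) Tangential regularity.}
Let $(w,\pi)=\mathcal W(1,h_0,v_0)$. By uniqueness, for $t\le T_0$ and small $\lambda$,
\[
(w,\pi)(e^{\lambda_0}t,x+\lambda',z)=\mathcal W\big(e^{-\lambda_0},h_0(\cdot+\lambda'),v_0(\cdot+\lambda')\big)(t,x,z).
\]
The right-hand side is smooth in $\lambda$. Hence all $Z^\alpha(w,\pi)$ lie in the same spaces on $(0,T_0)$. Moreover $\|Z^\alpha w\|_{\mathbb E}\lesssim\eps$ on that interval if \eqref{small} holds with $k\ge|\alpha|+2$. For $t\ge1$, one more derivative $Z_0$ converts $L^2$ bounds in time into pointwise bounds.

Finally, $\nabla X$ is uniformly close to the identity matrix, so $X'(t,\cdot,z)$ is a diffeomorphism of $\T^2$. We define
\[
(z+h,\,v,\,q)(t,X'(t,x,z),z)=(X_3,\,w,\,\pi)(t,x,z).
\]
This change of variables acts only on $x$. In the chain rule for two vertical derivatives, at most one factor carries both of them. That factor is in $L^2_zL^\infty_x$, and the others are bounded. The regularity and the bounds therefore pass to $(h,v,q)$, at the price of a fixed number of tangential derivatives. The same argument passes from a regular solution back to a solution in $\mathbb E$. \qed

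\section{Toolbox}
The following two classical results are used above. The first is \cite[Theorem IV.6.1]{Gal}, whose proof applies to the periodic slab.

\begin{Lem}[Stokes estimate]\label{lem:stokes}
Let $j\in\{0,1\}$, $f\in H^{j-1}(\Omega)$, and let $\gamma\in H^j(\Omega)$ have zero mean. The problem
\[
-\Delta w+\nabla\pi=f,\qquad\dv w=\gamma,\qquad w|_{\pa\Omega}=0,\qquad\int\pi=0
\]
has a unique solution, and $\|w\|_{H^{j+1}}+\|\pi\|_{H^j}\lesssim\|f\|_{H^{j-1}}+\|\gamma\|_{H^j}$.
\end{Lem}

\begin{Lem}[Interpolation]\label{lem:int}
Let $\|\cdot\|_{\mathsf X}$ be a seminorm invariant under horizontal translations. Let $n_0<n_1<n_2$ be integers with $n_1=(1-\vartheta)n_0+\vartheta n_2$. Then, with a constant independent of $\mathsf X$ and $\tau$,
\[
\sup_{[\tau/2,\tau]}\|f\|_{\mathsf X;n_1}\lesssim\Big(\sup_{[\tau/2,\tau]}\|f\|_{\mathsf X;n_0}\Big)^{1-\vartheta}\Big(\sup_{[\tau/2,\tau]}\|f\|_{\mathsf X;n_2}\Big)^{\vartheta}.
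\]
\end{Lem}
\begin{proof}
Compose the map $\lambda\mapsto f(e^{\lambda_0}\tau,\cdot+\lambda',\cdot)$ with a linear functional bounded by $\|\cdot\|_{\mathsf X}$. Apply the Landau--Kolmogorov inequality for $C^k$ norms on $[-\log2,0]\times\R^2$, and take the supremum over the functionals.
\end{proof}

\end{document}
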